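# A Polylogarithmic Approximation for $k$-Edge-Connectivity with Orientation Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of selecting and orienting edges of an undirected graph to obtain a $k$-edge-connected digraph of minimum cost, where the two orientations of an edge may have different costs. Khanna, Naor, and Shepherd gave a 4-approximation for $k=1$. Singh and Végh showed that for $k=2$ the natural linear program has integrality gap $\Omega(n)$ on $n$ nodes, and asked for a matching hardness result.

We give a deterministic polynomial-time $O(k^2\log^6(kn))$-approximation algorithm. The problem therefore has a polylogarithmic approximation for every fixed $k$, and no such hardness result holds for fixed $k$ unless P = NP. The analysis rests on a tree representation of Lipschitz functions on crossing families.

We also show that the polynomial dependence on $k$ is necessary. There is a $\delta>0$ such that approximation within $k^\delta$ is NP-hard for every sufficiently large fixed $k$, even for augmenting a mixed graph by undirected edges.

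## 1. Introduction

In many networks a connection can be operated in either direction, but not in both. A designer then has to decide which connections to build and how to direct them. Each decision alone is well understood. By a theorem of Nash-Williams [15], a graph has a $k$-edge-connected orientation exactly when it is $2k$-edge-connected. A cheapest such orientation can be found by submodular flows [5, 8]. A cheapest $2k$-edge-connected spanning subgraph can be approximated within a factor of 2 [13].

Khanna, Naor, and Shepherd [12] introduced the combined problem, in which the cost of an edge depends on its direction. They solved it exactly for rooted connectivity and gave a 4-approximation for strong connectivity. They conjectured that the natural linear program has constant integrality gap for every fixed connectivity $k$.

For symmetric costs and nonnegative supermodular requirements, Frank and Király [10] solved the minimum cardinality case, and Singh and Végh [19] gave a 6-approximation for general costs. Singh and Végh also disproved the conjecture of [12]. They exhibited a gap of $\Omega(n)$ for $k=2$, already for augmenting a mixed graph, and asked whether hardness of approximation matches this gap. To our knowledge, no $o(n)$-approximation was known for any $k\ge2$.

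We show that the approximability is governed by $k$: up to polylogarithmic factors, it lies between $k^\delta$ and $k^2$.

Our algorithm maintains a $k$-edge-connected orientation in which some arcs have not been paid for. It repeatedly buys arcs that allow many unpaid arcs to be reversed. At a loss of $O(k)$, only the minimum cuts of the current orientation matter in this step. The difficulty is that one new arc may help at many different places, so its cost cannot be charged to each use.

Our main structural tool (Lemma 2.5) shows that the cuts responsible for this sharing can be arranged in a tree. A new arc is heavily shared only along a chain of sets that alternately have out-degree $k$ and in-degree $k$. Such a chain confines the sharing to one of polynomially many regions, and a dynamic program over these regions can exploit it.

Several ingredients have precedents. The greedy choice by cost per unit of progress resembles the algorithm of Klein and Ravi [14]. Our jumps are the exchange arcs of submodular flow algorithms [8], and our tolls follow online packing [2]. Lemma 2.5 extends the use of cross-free families and tree-compositions in [5, 9]. Its proof works in a product of two trees, in the spirit of Guirardel's core [11]. Covering a cross-free family by arcs, without reorientation, was recently studied by Neuwohner, Silina, and Zlatin [16]. Our hardness proof adapts the reductions for fixed-cost flows in [3, 6].

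### 1.1. Formal Statement of Results

Graphs may have parallel edges. A digraph is *$k$-edge-connected* if at least $k$ arcs leave every nonempty proper subset of its nodes. We use the problem names of [19].

> **Asymmetric Augmentation with Orientation Constraints**
>
> *Input:* An undirected graph $G=(V,E)$ on $n$ nodes, a cost in $\mathbb Z_+\cup\{\infty\}$ for each of the two orientations of every edge, and an integer $k\ge 1$.
>
> *Find:* A minimum cost $k$-edge-connected digraph on $V$ that contains at most one orientation of each edge.

We assume that the optimum value, denoted by OPT, is finite.

**Theorem 1.1.** *There is a deterministic $O(k^2\log^6(kn))$-approximation algorithm for Asymmetric Augmentation with Orientation Constraints. Its running time is polynomial even when $k$ is part of the input.*

The integrality gap of [19] concerns the following special case.

> **Augmenting a Mixed Graph with Orientation Constraints**
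>
> *Input:* A node set $V$, a set $A$ of arcs, sets $E$ and $E^*$ of undirected edges, costs $c:E^*\to\mathbb Z_+$, and an integer $k$.
>
> *Find:* A minimum cost set $F\subseteq E^*$ such that $A$, together with some orientation of $E\cup F$, is $k$-edge-connected.

**Theorem 1.2.** *The following hold for Augmenting a Mixed Graph with Orientation Constraints.*

1. *There is a $\delta>0$ such that, for every sufficiently large fixed $k$, approximation within $k^\delta$ is NP-hard.*
2. *If $k$ is part of the input, then for every $\varepsilon>0$ there is no polynomial-time $2^{\log^{1-\varepsilon}n}$-approximation unless NP has quasi-polynomial-time algorithms.*

Section 2 proves Theorem 1.1, and Section 3 proves Theorem 1.2.

## 2. Approximation Algorithm for Asymmetric Augmentation

Section 2.1 reduces Theorem 1.1 to the search for a single improvement, stated as Theorem 2.2. Section 2.2 describes the search. Sections 2.3–2.5 develop the structure needed for its analysis, which is completed in Section 2.6.

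We write $\bar X=V\setminus X$. A *$u\bar v$-set* contains $u$ and not $v$. A set *splits* $X$ if it contains some but not all of $X$. An arc *covers* $X$ if it leaves $X$. For an arc set $f$, let $f[X]$ be the arcs with both ends in $X$. For a vector $\mu$, let $\mu(X)=\sum_{v\in X}\mu(v)$. Logarithms are to base 2.

A family $\mathcal F$ of nonempty proper subsets of $V$ is *crossing* if $X\cap Y$ and $X\cup Y$ belong to $\mathcal F$ whenever $X,Y\in\mathcal F$, $X\cap Y\ne\emptyset$, and $X\cup Y\neq V$. A vector $\mu\in\mathbb Z^V$ is *$\mathcal F$-admissible* if $\mu(V)=0$ and $\mu(X)\ge0$ for all $X\in\mathcal F$.

We use three classical results; see also [18].

- **Orientations** [5, 8]. The fractional orientations of a graph in which every nonempty proper node set has out-degree at least $k$ form an integral polytope. One can optimize over it in polynomial time.
- **Arborescences** [4]. A $k$-edge-connected digraph has $k$ arc-disjoint spanning out-arborescences from any root. They can be found in polynomial time.
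- **Cross-free families** [5]. Suppose any two members of a family on a set $\Omega$ are nested, are disjoint, or have union $\Omega$. Repeated members are allowed. Then there are a directed tree and a map from $\Omega$ to its vertices such that the members are the preimages of the tail sides of the tree arcs, one for each arc.

### 2.1. Greedy Algorithm

For each ordered pair $(u,v)$, keep the $2k$ edges between $u$ and $v$ that are cheapest in that direction, and discard edges kept for neither direction. A minimal solution has at most $k$ parallel arcs in each direction, so any discarded edge in it can be exchanged for an unused kept edge. Hence we may assume $m:=|E|\le2kn^2$. Put
$$h=\lfloor\log n\rfloor+1,\qquad \gamma=4+4\lceil\log m\rceil .$$

We maintain a set $B$ of bought arcs. Let $G_B$ consist of the edges with at least one orientation in $B$. To start, price each edge by its cheaper orientation and compute a 2-approximate $2k$-edge-connected spanning subgraph [13]. Buy the cheaper orientations of its edges, and all arcs of cost zero. This costs at most $2\,\mathrm{OPT}$.

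In each iteration, compute a $k$-edge-connected orientation $D=(V,A)$ of $G_B$ with the fewest arcs outside $B$. Call these arcs *unpaid*, and let $d(B)$ be their number. If $d(B)=0$, return $D$.

Otherwise, reset the cost $c$ of all bought arcs to zero. For $e=(x,y)\in A$, let $\bar e$ be its reverse and put $\partial e=\mathbf 1_y-\mathbf 1_x$. Let $p_e=1$ if $e$ is unpaid and $p_e=0$ otherwise. We extend $\partial$ and $p$ linearly to sets and multisets of arcs. Reversing $f\subseteq A$ changes the out-degree of $X$ by $\partial f(X)$. The arc $e$ is *flippable* if $c(\bar e)<\infty$.

A *link* is a finite-cost orientation of an edge outside $G_B$. Let
$$\mathcal C=\{X:\ \emptyset\ne X\subsetneq V,\ d_A^{out}(X)=k\}.$$
This family is crossing by submodularity. For a crossing family $\mathcal F$ and an arc set $S$, let $\mathcal F/S$ consist of the members covered by no link in $S$. It is again crossing, since an arc leaving $X\cap Y$ or $X\cup Y$ leaves $X$ or $Y$.

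An *improvement* is a pair $(g,S)$, where $g\in\{0,\dots,\gamma\}^A$ and $S$ is a set of finite-cost arcs, such that

- $p(g)\ge1$,
- $\bar e\in S$ whenever $g_e>0$, and
- $\partial g$ is $(\mathcal C/S)$-admissible.

**Lemma 2.1.** *Every improvement satisfies $d(B\cup S)\le d(B)-p(g)/(2k\gamma)$.*

*Proof.* We construct a fractional orientation of $G_{B\cup S}$. Reverse each $e\in A$ to the extent $g_e/(2k\gamma)\le1/(2k)$. Orient each new edge along its link in $S$, using both directions equally if $S$ contains both.

A nonempty proper set outside $\mathcal C$ retains out-degree at least $(k+1)(1-\frac1{2k})\ge k$. A member of $\mathcal C$ covered by a link in $S$ loses at most $\frac12$ and gains at least $\frac12$. The other members of $\mathcal C$ lose nothing, by admissibility.

The total value on arcs outside $B\cup S$ is at most $d(B)-p(g)/(2k\gamma)$. Integrality of the orientation polytope completes the proof. ∎

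**Theorem 2.2.** *There is a polynomial-time procedure that, given a rational $\lambda>0$, either returns an improvement with $c(S)\le2p(g)/\lambda$ or fails. If it fails, then*
$$p(f^*)\le O(kh^4)\,\lambda\Big(c(Q^*)+\sum_{e\in f^*}c(\bar e)\Big)$$
*for every set $f^*$ of flippable arcs and every set $Q^*$ of links such that $\partial f^*$ is $(\mathcal C/Q^*)$-admissible.*

*Proof of Theorem 1.1.* Suppose $d=d(B)>0$. Then $\mathrm{OPT}\ge1$, since $B$ contains all arcs of original cost zero. Try $\lambda=m,m/2,m/4,\dots$ in turn. If an unpaid arc costs at most $1/\lambda$, buy it. Otherwise run the procedure, and buy $S$ if it returns an improvement. The iteration ends with the first purchase. By Lemma 2.1, we pay at most $4k\gamma/\lambda$ per unit decrease of $d(B)$.

Suppose nothing is bought for some $\lambda$, and let $D^*$ be an optimal solution. Then $D^*$ contains at most $\lambda\,\mathrm{OPT}$ unpaid arcs. Let $Q^*$ be the links in $D^*$. Let $f^*$ consist of the arcs of $A$ whose reverses lie in $D^*$, together with all unpaid arcs outside $D^*$. The reverse of an unpaid arc is already bought, so $c(Q^*)+\sum_{e\in f^*}c(\bar e)\le\mathrm{OPT}$.

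Reversing $f^*$ in $D$ and adding $Q^*$ gives a supergraph of $D^*$. Hence $\partial f^*$ is $(\mathcal C/Q^*)$-admissible, and
$$d-\lambda\,\mathrm{OPT}\le p(f^*)\le O(kh^4)\,\lambda\,\mathrm{OPT}.$$
A purchase therefore occurs after polynomially many trials, with $1/\lambda=O(kh^4)\,\mathrm{OPT}/d$. This also holds if the first trial succeeds, since $d\le m$.

Each unit decrease of $d$ thus costs $O(k^2h^4\gamma)\,\mathrm{OPT}/d$. Summing the harmonic series gives total cost $O(k^2h^4\gamma\log m)\,\mathrm{OPT}=O(k^2\log^6(kn))\,\mathrm{OPT}$. ∎

### 2.2. Searching for an Improvement

The family $\mathcal C$ can be exponentially large. The next lemma supplies a polynomial substitute.

**Lemma 2.3.** *One can compute in polynomial time a family $\mathcal Z$ with the following property. Whenever $Y\subseteq X$ and $\bar Y,X\in\mathcal C$, some $Z\in\mathcal Z$ satisfies $Y\subseteq Z\subseteq X$.*

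*Proof.* For each root, fix $k$ arc-disjoint spanning out-arborescences of $D$. For each of them, put into $\mathcal Z$ the descendant set of every node (including the node itself) and the difference of every two such sets.

Given $Y\subseteq X$, choose a root outside $X$. Exactly $k$ arcs enter $Y$, so each of the $k$ arborescences enters $Y$ exactly once. Exactly $k$ arcs leave $X$, so one of them leaves $X$ at most once. Suppose this arborescence enters $Y$ at $y$. It reaches every node of $Y$ from $y$ by a path inside $Y$. Take the descendants of $y$, and remove those below the arc leaving $X$ if that arc is below $y$. The resulting set lies between $Y$ and $X$. ∎

A *region* is a set $V\setminus(Z_1\cup Z_2)$ with $Z_1,Z_2\in\mathcal Z$.

**Routes.** A *route* is a walk on $V$ with two kinds of steps. A *flip* of a flippable arc $(x,y)\in A$ goes from $y$ to $x$. A *jump* $(u,v)$ goes from $u$ to $v$. A set $S$ *supports* a flip of $e$ if $\bar e\in S$. It supports a jump $(u,v)$ if $\mathcal C/S$ has no $u\bar v$-set.

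Suppose $g$ counts the flips in a collection of closed routes. Then
$$\partial g=\sum_{\text{jumps }(u,v)}(\mathbf 1_v-\mathbf 1_u).$$
So $\partial g$ is $(\mathcal C/S)$-admissible whenever $S$ supports all the steps.

For a link $q$, let $\rho_q(u,v)$ be the minimum cost of a link set $S$ such that $S+q$ supports the jump $(u,v)$. To compute it, reverse $k$ arc-disjoint $u$–$v$ paths of $D$. The $u\bar v$-sets in $\mathcal C$ are exactly the $u\bar v$-sets left by no arc of the resulting digraph. Hence $\rho_q(u,v)$ is a shortest path length, with these arcs and $q$ at length zero and the other links at their costs.

**Contexts.** A *context* is a triple $(j,q,Z)$ consisting of a level $j\in\{0,\dots,h-1\}$, a link $q$, and a region $Z$. It describes routes that flip arcs only in $Z$ and use $q$ for free. There is also one *top context*, with level $h$, $Z=V$, and no link. For it we read $c(q)=0$ and $S+q=S$.

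Put $\Lambda=h(h+1)\lambda$. Each context has its own *tolls* $w\in\mathbb Q_+^A$, initially zero. It also has an *auxiliary digraph* on $V$, with the following arcs and gains.

1. Each flip of an arc $e\in A[Z]$ has gain $p_e-w_e-\Lambda c(\bar e)$.
2. Each jump $(u,v)$ with $\rho_q(u,v)<\infty$ has gain $-\Lambda\rho_q(u,v)$.
3. For each context $(j-1,q',Z')$ with $Z'\subseteq Z$, let $\Gamma'(x,y)$ be the maximum gain of an $x$–$y$ path in its final auxiliary digraph. If $x\neq y$ and such a path exists, there is an arc $(x,y)$ of gain
$$\Gamma'(x,y)-\Lambda c(q')-w(A[Z']).$$

A walk in this digraph may count the same unpaid arc many times. We control this by converting walks into routes. For a collection of steps, $p$ and $w$ denote sums over its flips, with multiplicity.

A *certificate* for gain $\beta$ from $x$ to $y$ at *rate* $\theta$ is a pair $(P,S)$. Here $P$ is an $x$–$y$ route without repeated nodes, its flips lie in $A[Z]$, it is supported by $S+q$, and
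$$p(P)-w(P)-\theta c(S)\ge\beta .$$
A pair $(C,S)$ is *profitable* if $C$ is a collection of closed routes supported by $S+q$, each arc is flipped at most twice in $C$, and $p(C)-w(C)>\lambda c(S)$.

**Claim 2.4.** *Suppose the arcs of an auxiliary path or cycle of total gain $\beta$ have certificates at rate $\theta\ge h\lambda$. Then we can find either a profitable pair or a certificate for gain $\beta$ between its ends at rate $\theta-h\lambda$. For a cycle with $\beta>0$, we find a profitable pair.*

*Proof.* Take two consecutive certificates $(P_1,S_1)$ and $(P_2,S_2)$ at a rate $\theta'\ge\lambda$. Decompose the concatenation of $P_1$ and $P_2$ into a route $P$ without repeated nodes and a collection $C$ of closed routes. Put $S=S_1\cup S_2$. If $(C,S)$ is not profitable, then
$$p(P)-w(P)-(\theta'-\lambda)c(S)\ \ge\ \sum_{i=1,2}\big(p(P_i)-w(P_i)-\theta'c(S_i)\big).$$
There are at most $n\le2^h$ certificates, so $h$ rounds of pairwise merging suffice. For a cycle the final route is empty, and it cannot certify a positive gain. ∎

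**The procedure.** Process the contexts by increasing level, and put $\theta_j=\Lambda-jh\lambda$. On finishing a context of level $j$, we will have certificates at rate $\theta_{j+1}$ for all its maximum path gains.

This provides certificates at rate $\theta_j$ for all auxiliary arcs at level $j$. For flips and jumps they are immediate. For an arc of the third kind, take the lower-level certificate $(P,S)$ and use $(P,S+q')$, noting that $w(P)\le w(A[Z'])$.

Within a context, repeat the following steps.

1. If there is a cycle of positive gain, apply Claim 2.4 to it. Otherwise apply the claim to a maximum gain path for each ordered pair of nodes joined by a path.
2. If no profitable pair arises, finish the context.
3. Otherwise record one profitable pair $(C,S)$. Replace $w_e$ by $2w_e+1/m$, once for each arc $e$ flipped in $C$.
4. If the pairs recorded in this context satisfy $\sum p(C)\ge\lambda c(q)$, stop the procedure. Return the vector $g$ counting all their flips, and the union of their sets $S$ with $q$.

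The procedure *fails* if it finishes every context.

Just before a toll is increased, we have $w_e\le w(C)<p(C)\le2m$. After $i$ increases it equals $(2^i-1)/m$. Each toll is therefore increased at most $2+2\log m$ times, which gives $g_e\le\gamma$ and a polynomial number of repetitions. All gains have polynomial bit length.

A returned pair is thus an improvement. Its cost is at most $\sum p(C)/\lambda+c(q)\le2p(g)/\lambda$.

Each execution of step 3 raises $w(A)$ by at most $w(C)+1\le2p(C)$. So if the procedure fails, every context satisfies
$$w(A)\le2\lambda c(q).\tag{1}$$
Moreover, no auxiliary digraph has a cycle of positive gain. Each therefore has a rational *potential*, that is, a function $\pi^*$ such that $\pi^*(x)-\pi^*(y)$ is at least the gain of every arc $(x,y)$.

It remains to derive the inequality of Theorem 2.2 from these facts. The constructions that follow are used only in the analysis.

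### 2.3. Tree Models

Let $\mathcal F$ be a crossing family, and let $Q$ be a set of links with weights $\omega\ge0$. Define $\operatorname{dist}(u,v)$ as the minimum weight of a subset of $Q$ covering all $u\bar v$-sets of $\mathcal F$, or $\infty$ if there is no such subset. The triangle inequality holds because every $u\bar z$-set is a $u\bar v$-set or a $v\bar z$-set.

A function $\pi$ is *$(\mathcal F,Q)$-Lipschitz* if
$$\pi(v)-\pi(u)\le\operatorname{dist}(u,v)\qquad\text{for all }u,v.$$
A function that is Lipschitz on a nonempty subset $W$ extends to a Lipschitz function on $V$. Indeed, take $v\mapsto\min_{u\in W}\big(\pi(u)+\min\{M,\operatorname{dist}(u,v)\}\big)$ for large $M$.

A *tree model* consists of a directed tree $T$, a map $\varphi:V\to V(T)$, and integer heights $\eta$ on $V(T)$ that increase by one along every arc. We require two properties.

- **(M1)** For each arc $e$ of $T$, the set $X_e$ of nodes mapped to its tail side belongs to $\mathcal F$.
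- **(M2)** For each link $q=(a,b)\in Q$, no vertex on the tree path from $\varphi(a)$ to $\varphi(b)$ is more than $\omega(q)$ higher than an earlier vertex of that path.

The model *represents* $\pi=\eta\circ\varphi$. Since $\pi+\sum_e\mathbf 1_{X_e}$ is constant,
$$\pi\cdot\mu=-\sum_{e}\mu(X_e)\qquad\text{whenever }\mu(V)=0.\tag{2}$$

**Lemma 2.5.** *Let $\omega$ be integral. An integer function is $(\mathcal F,Q)$-Lipschitz if and only if it has a tree model.*

We prove this in Section 2.4. For rational data we apply it after scaling by a common denominator. First we record a consequence. We identify a jump $(u,v)$ with the vector $\mathbf 1_v-\mathbf 1_u$.

**Lemma 2.6.** *Let $\omega$ be integral, and let $\mu$ be $(\mathcal F/Q)$-admissible. There are an integer Lipschitz function $\psi$ and a decomposition of $\mu$ into jumps such that each jump $(u,v)$ satisfies*
$$\mu(u)<0<\mu(v)\qquad\text{and}\qquad\psi(v)-\psi(u)=\operatorname{dist}(u,v)<\infty.$$

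*Proof.* Consider the uncapacitated transshipment problem with demands $\mu$ and arc costs $\operatorname{dist}$. If it is infeasible, some set $W$ with $\mu(W)<0$ is left by no pair of finite distance. Then $-\mathbf 1_W$ is $(\mathcal F/Q,\emptyset)$-Lipschitz. Lemma 2.5, equation (2), and admissibility give $-\mu(W)\le0$, a contradiction.

Take integral optimal primal and dual solutions. By the triangle inequality, all flow can be sent directly from sources to sinks. Complementary slackness gives the equalities. ∎

### 2.4. Uncrossing Two Tree Models

*Proof of Lemma 2.5.* Suppose $\pi$ has a model, and let $S\subseteq Q$ cover all $u\bar v$-sets. Follow the tree path from $\varphi(u)$ to $\varphi(v)$. Whenever we reach a forward arc $e$, choose $q\in S$ covering $X_e$, and continue as far as our path agrees with the path of $q$. This segment rises by at most $\omega(q)$. No link is chosen twice, and all remaining steps descend. Hence $\pi(v)-\pi(u)\le\omega(S)$.

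Conversely, let $\pi$ be Lipschitz. For each pair $u,v$ we construct a function $\pi_{uv}$ that has a model and satisfies $\pi_{uv}(u)=\pi(u)$ and $\pi_{uv}(v)\ge\pi(v)$. If $\pi(v)\le\pi(u)$, take a constant.

Otherwise the $u\bar v$-sets of $\mathcal F$ form a nonempty family closed under union and intersection. Draw an arc $(x,y)$ of length zero whenever every member containing $x$ contains $y$. The members are exactly the $u\bar v$-sets left by none of these arcs. Add the links, with lengths $\omega$, and let $\ell(x)$ be the distance from $u$ to $x$. The links on any $u$–$v$ path cover all the members, so $\ell(v)\ge\pi(v)-\pi(u)$. Put
$$\pi_{uv}(x)=\min\{\pi(u)+\ell(x),\ \pi(v)\}.$$
Its nonempty proper sublevel sets belong to $\mathcal F$, and it increases by at most $\omega(q)$ along each link $q$. It therefore has a model whose tree is a directed path.

We have $\pi=\min_u\max_v\pi_{uv}$. So it suffices to show that functions with models are closed under minimum and maximum. Complementing $\mathcal F$, reversing links and tree arcs, and negating heights exchanges the two operations. We treat the minimum of two models $(T_i,\varphi_i,\eta_i)$, $i=1,2$.

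**An enlarged ground set.** Map $v\in V$ to the point $\varphi(v)=(\varphi_1(v),\varphi_2(v))$. For each link $(a,b)$, form a walk from $\varphi(a)$ to $\varphi(b)$ by interleaving its two tree paths, changing one coordinate at a time. Traverse the tree arcs in nondecreasing order of the number of nodes of $V$ on their $a$-side. This is compatible with the order along each path.

Let $\Omega$ consist of $\varphi(V)$ and all points of these walks. Put $\eta=\min\{\eta_1,\eta_2\}$ on $\Omega$. For an arc $e$ of $T_i$, let $\tilde X_e$ be the set of points whose $i$th coordinate is on the tail side of $e$. For arcs $e$ of $T_1$ and $e'$ of $T_2$, we claim that
$$\tilde X_e\cap\tilde X_{e'}\ne\emptyset\quad\Longrightarrow\quad X_e\cap X_{e'}\ne\emptyset\ \text{ or }\ X_e\cup X_{e'}=V.\tag{3}$$
Suppose $X_e$ and $X_{e'}$ are disjoint. A common point must then lie on the walk of a link $(a,b)$, and each of the two sets contains $a$ or $b$. Say $a\in X_e$ and $b\in X_{e'}$. At the common point, $e'$ has been traversed and $e$ has not. Hence $|V\setminus X_{e'}|\le|X_e|$, and disjointness gives $X_e\cup X_{e'}=V$.

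**Boxes and blocks.** For each integer $t$ with $\min\eta\le t<\max\eta$, consider all choices of a component $H_i$ of $T_i[\eta_i>t]$ for $i=1,2$. If $H=(H_1\times H_2)\cap\Omega$ is nonempty, call it a *box of level $t$*. These boxes partition $\{\eta>t\}$.

All boundary arcs of $H_i$ enter $H_i$, and their tail sides partition $T_i-H_i$. The sets $\tilde X_e$ for the boundary arcs of $H_1$ and $H_2$ thus have union $\Omega\setminus H$. For each connected component of their intersection graph, call the union of its sets a *block* of $H$. The blocks partition $\Omega\setminus H$. By (3) and the crossing property, the preimage in $V$ of each block belongs to $\mathcal F\cup\{V\}$.

Let $\mathcal K$ be the family of all blocks of all boxes, with multiplicity. It has three properties.

*(a) The function $\eta+\sum_{K\in\mathcal K}\mathbf 1_K$ is constant.* The indicators of the blocks of level $t$ sum to a constant minus the indicator of $\{\eta>t\}$. Now sum over $t$.

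*(b) Each step of a link's walk crosses at most one block.* Let its ends be $z\in K$ and $z'\notin K$, where $K$ is a block of a box $H$ of level $t$. The step traverses a boundary arc, say of $H_1$, and the first coordinate of $z'$ lies in $H_1$. If the common second coordinate were outside $H_2$, then $z$ and $z'$ would lie in the same block. Hence $z'\in H$ and $\eta(z)\le t<\eta(z')$. A step changes $\eta$ by at most one, so it determines $t$, then $H$, and then $K$.

*(c) The family $\mathcal K$ is cross-free.* Consider boxes $H$ and $H'$ of levels $t\le t'$. Each $H_i'$ is contained in $H_i$ or disjoint from it.

If both are contained, then each component of $T_i-H_i$ lies in a component of $T_i-H_i'$. So each block of $H$ lies in a block of $H'$.

Otherwise, say $H_1\cap H'_1=\emptyset$. The component of $T_1-H_1$ containing $H_1'$ and the component of $T_1-H_1'$ containing $H_1$ together contain all vertices of $T_1$. Thus some block $K$ of $H$ and some block $K'$ of $H'$ have union $\Omega$. Every other block of $H$ lies in $K'$, and every other block of $H'$ lies in $K$. In either case no two blocks cross.

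**The new model.** Represent $\mathcal K$ by a directed tree. By (a), $\eta$ extends to heights that increase by one along each arc. By (b), the walk of a link $q$ maps to a walk in this tree, possibly with stationary steps. That walk visits the vertices of the tree path of $q$ in order.

Along the walk, neither $\eta_1$ nor $\eta_2$ exceeds an earlier value by more than $\omega(q)$. The same holds for their minimum, which proves (M2). Finally, delete every arc whose tail side contains all of $\varphi(V)$, together with its head side. This affects no path between images of nodes of $V$, and it ensures (M1). ∎

### 2.5. Cuts Along a Single Link

We next describe how an admissible vector can depend on one link.

**Lemma 2.7.** *Let $\mathcal G$ be crossing, let $q=(a,b)$ be a link, and let $\mu$ be $(\mathcal G/q)$-admissible. There are a decomposition of $\mu$ into jumps $(u,v)$ with $\mu(u)<0<\mu(v)$, and a possibly empty chain of $a\bar b$-sets*
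$$X_1\subseteq Y_1\subseteq X_2\subseteq\dots\subseteq Y_{s-1}\subseteq X_s,\qquad X_i,\bar Y_i\in\mathcal G,$$
*with the following properties.*

1. *No jump enters $X_i$, and exactly $-\mu(X_i)>0$ jumps leave it.*
2. *For each jump $(u,v)$, the link $q$ covers all $u\bar v$-sets of $\mathcal G$. If the jump leaves no $X_i$, then $\mathcal G$ has no $u\bar v$-set.*

*Proof.* Apply Lemma 2.6 with $Q=\{q\}$ and $\omega(q)=1$, and take a tree model of $\psi$. The tree path of a jump of distance zero has no forward arc and has net rise zero. It is therefore empty.

For a jump of distance one, every forward arc of its path lies on the path of $q$ and is traversed forward there too. The common subpath rises by at most one, and all other steps descend. Since the total rise is one, the path of the jump is a subpath of the path of $q$, in the same direction.

Let $X_1,\dots,X_s$ be the tail-side sets of those forward arcs on the path of $q$ that some jump traverses. By (M2), there is a backward arc between any two of them. Let $Y_i$ be the $a$-side of such an arc between $X_i$ and $X_{i+1}$. Both properties follow. ∎

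For disjoint sets $L$ and $R$, let $\mathcal C(L,R)$ be the crossing family of members of $\mathcal C$ that split neither $L$ nor $R$. The next two claims give conditions under which such a restriction does not affect a jump.

**Claim 2.8.** *Let $\mathcal F$ be crossing, let $X\in\mathcal F$, and let $u,v$ lie on the same side of $X$. If $\mathcal F$ has a $u\bar v$-set, then it has one that does not split the other side.*

*Proof.* Suppose a $u\bar v$-set $W\in\mathcal F$ splits the other side. Take $W\cap X$ if $u,v\in X$, and $W\cup X$ otherwise. ∎

**Claim 2.9.** *Let $Y\subseteq X\subseteq Y'$ with $\bar Y,X,\overline{Y'}\in\mathcal C/S$. Let $q=(a,b)$ be a link with $a\in Y$ and $b\notin Y'$, and let $u,v\in Y'\setminus X$. If $S+q$ covers all $u\bar v$-sets of $\mathcal C(Y,\overline{Y'})$, then it covers all $u\bar v$-sets of $\mathcal C$.*

*Proof.* Put $R=\overline{Y'}$, and suppose $W\in\mathcal C/(S+q)$ is a $u\bar v$-set.

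- If $W$ meets both $X$ and $R$, take $W\cup X\cup R$.
- If $W$ meets $R$ but not $X$, take $W\cup R$.
- If $W$ misses $R$, then $b\notin W$ and hence $a\notin W$. Take $W\cap\bar Y$.

In each case the new set belongs to $\mathcal C/S$ by the crossing property. It is a $u\bar v$-set, splits neither $Y$ nor $R$, and is not covered by $q$. This contradicts the assumption. ∎

### 2.6. Proof of Theorem 2.2

Assume that the procedure fails, and fix $f^*$ and $Q^*$ as in the theorem. We bound $p(f^*)$ by a recursive decomposition. A *state* of the recursion consists of

- a context $(j,q_0,Z)$, with its tolls $w$ and a potential $\pi^*$;
- disjoint sets $L,R$ such that $U:=V\setminus(L\cup R)\subseteq Z$;
- sets $f\subseteq f^*$ and $Q\subseteq Q^*$, a vector $\tau\in\mathbb Z^V$, and a function $\pi:V\to\mathbb Q$.

The sets $L$ and $R$ act as contracted nodes, and $\tau$ records the imbalance left by earlier cuts. The context link $q_0$ has weight zero, and every other link has weight $\omega(q)=\Lambda c(q)$. Call $v\in U$ *active* if $\tau(v)\ne0$ or $v$ is an end of an arc of $f$. We require the following.

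- **(S1)** The vector $\mu:=\partial f+\tau$ is $(\mathcal C(L,R)/Q)$-admissible.
- **(S2)** The function $\pi$ is $(\mathcal C(L,R),Q)$-Lipschitz and equals $\pi^*$ at all active nodes.
- **(S3)** $\|\tau\|:=|\tau(L)|+|\tau(R)|+\sum_{v\in U}|\tau(v)|\le72k$.
- **(S4)** The link $q_0$ has no end in $U$. Every other link of $Q$ has an end in $U$.

By (S2), $\pi$ is constant on $L$ and on $R$. For $e\in f[U]$, define the slack
$$\sigma_e=\pi^*\cdot\partial e-\big(p_e-w_e-\Lambda c(\bar e)\big)\ge0.$$
The *value* of the state is
$$\operatorname{val}=\pi\cdot\mu-\sigma(f[U]).$$

The initial state has the top context, $L=R=\emptyset$, $f=f^*$, $Q=Q^*$, $\tau=0$, and $\pi=\pi^*$. The jump arcs give (S2). Its tolls vanish by (1), so its value is
$$p(f^*)-\Lambda\sum_{e\in f^*}c(\bar e).\tag{4}$$
In a state with $U=\emptyset$, all links have weight zero. By Lemma 2.6, $\mu$ is then a sum of jumps of distance zero, so the value is at most zero.

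The recursion alternates between two operations. The first halves $U$, but may create *through links*, which have one end in $L$ and the other in $R$. The second removes them. A *piece* is defined like a state, except that through links are allowed and we also require $\sum_{v\in U}|\tau(v)|\le k$.

**Lemma 2.10.** *A state with $U\neq\emptyset$ can be replaced by pieces $P$ with the same context and potential, and with link sets $Q_P\subseteq Q$. The sets $U_P$ are disjoint subsets of $U$ of size at most $|U|/2$, and*
$$\operatorname{val}\le\sum_P\operatorname{val}(P),\qquad\sum_P\omega(Q_P)=O(\omega(Q)).$$

*Proof.* Take a tree model $T$ of $\pi$, and undo the scaling of its heights. Each of $L$ and $R$, if nonempty, maps to one vertex. Mark these vertices. Mark a vertex whose deletion leaves at most $|U|/2$ nodes of $U$ in each component.

Next mark at most 72 vertices whose deletion leaves components of $|\tau|$-mass at most $k$ on $U$. To find them, root the tree and repeatedly remove a lowest subtree of mass greater than $k$, marking its root. Finally mark all branching vertices of the subtree spanned by the marks.

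Cut $T$ at the marks, keeping a copy of each mark in every incident part. Each resulting subtree $P$ has one or two marks, and only $O(1)$ of them have two. Project $T$ onto $P$ by sending every vertex to its nearest vertex of $P$. Let $L_P$ and $R_P$ be the sets of nodes sent to the marks, with $R_P=\emptyset$ if there is only one mark. Let $\pi_P$ be the height after projection. Keep $f$ and $\tau$, and obtain $Q_P$ by deleting the links inside $L_P$ or inside $R_P$.

Each of $L$ and $R$ lies in $L_P$ or in $R_P$, so (S1) and (S3) persist. The subtree $P$ is a model of $\pi_P$, and $\pi_P=\pi$ on $U_P$, which gives (S2).

By (2), $\pi\cdot\mu=\sum_P\pi_P\cdot\mu$. The sets $f[U_P]$ are disjoint subsets of $f[U]$, so the inequality for the values follows. Finally, a link has an end in at most two sets $U_P$ and is a through link in $O(1)$ pieces. ∎

**Lemma 2.11.** *A piece with context $(j,q_0,Z)$, $j\ge1$, can be replaced by states, called its children, in one of two ways.*

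1. *There is one child, with the same context and potential, and*
$$\operatorname{val}\le\operatorname{val}(\mathrm{child})+O(k)\,\omega(Q).$$
2. *There are three children. Two have the same context and potential as the piece, and their sets $U$ are disjoint. The third has a context $(j-1,q,Z')$ with $q\in Q-q_0$ and $Z'\subseteq U$. Moreover,*
$$\operatorname{val}\le\sum\operatorname{val}(\mathrm{child})+O(k)\big(\omega(Q)+w(A[Z'])\big).$$

*The set $U$ of each child is contained in that of the piece. Apart from context links, the children receive only links with an end in $U$. A link with one end in $U$ goes to at most one child. A link with two ends in $U$ goes to at most two children, and has both ends in the set $U$ of at most one of these.*

*Proof.* If there is no through link, the piece is already a state. Otherwise choose a through link $q=(a,b)$, preferring $q_0$ if it is one. Rename $L$ and $R$ so that $a\in L$ and $b\in R$. Let $Q_0$ be the links of $Q$ with an end in $U$.

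**Step 1: Keeping one through link.** Suppose that $\tau(R)>2k$ or that some link $q'\in Q$ goes from $R$ to $L$. Then add $y(\mathbf 1_b-\mathbf 1_a)$ to $\tau$, with $y$ chosen so that $\tau(R)=2k$. This makes $\|\tau\|\le6k$.

Here $|y|=O(k)$. The value falls by $y(\pi(a)-\pi(b))$, which is at most $|y|\omega(q)$ if $y<0$ and at most $y\omega(q')$ if $y>0$.

Whether or not we changed $\tau$, we now have $\tau(R)\le2k$, and $\mu$ is admissible for $\mathcal C(L,R)/(Q_0+q)$. To see this, consider $X\in\mathcal C(L,R)$.

- If $X$ does not separate $L$ and $R$, nothing has changed for it.
- If $X$ contains $L$ but not $R$, then $q$ covers it.
- If $X$ contains $R$ but not $L$, then either $\mu(X)\ge-k-k+2k=0$, or $\tau$ is unchanged and no through link covered $X$.

Discard all links outside $Q_0+q$. This preserves the Lipschitz property. If $q=q_0$, we have obtained the child. So assume $q\ne q_0$.

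**Step 2: Removing $O(k)$ jumps.** Apply Lemma 2.7 to $\mathcal G=\mathcal C(L,R)/Q_0$. If $s=0$, discard $q$ to obtain the child. Otherwise, for every $i$,
$$0>\mu(X_i)=\partial f(X_i)-\tau(R)-\tau(U\setminus X_i).$$
At most $k$ arcs of $f$ leave $X_i$, so $\partial f(X_i)\ge-k$. It follows that
$$\mu(X_i)\ge-4k,\qquad\partial f(X_i)<3k,\qquad\tau(R)>-2k.$$
Thus at most $4k$ jumps leave $X_i$, at most $5k$ arcs of $f$ cross it, and $\|\tau\|\le6k$.

Remove every jump that leaves some $X_i$ with $i\le4$ or $i\ge s-2$, and subtract it from $\tau$ and $\mu$. There are at most $28k$ such jumps. Each lowers the value by at most $\omega(Q_0+q)$, and their ends in $U$ were already active. Now $\|\tau\|\le62k$. If $s\le7$, no remaining jump needs $q$, and discarding $q$ gives the child.

**Step 3: The two outer children.** Assume $s\ge8$, and put
$$V_1=X_3,\qquad V_2=X_{s-1}\setminus X_3,\qquad V_3=V\setminus X_{s-1}.$$
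Every remaining jump lies inside one $V_i$. Those that still leave some $X_i$ have both ends in $X_{s-2}\setminus X_4$.

Let $\mu_i$ agree with $\mu$ on $V_i$ and vanish elsewhere. It is the sum of the jumps inside $V_i$. Put $f_i=f[V_i]$ and $\tau_i=\mu_i-\partial f_i$. At most $10k$ arcs of $f$ join different parts, so $\|\tau_i\|\le72k$. The support of $\tau_i$ lies in $V_i$, and its nodes in $U$ are active.

Let $Q_i$ be the links of $Q_0$ with an end in $V_i$. No link of $Q_0$ joins $X_i$ and $\bar Y_i$, because both sets belong to $\mathcal G$. In particular, none joins $V_1$ and $V_3$, none joins $L$ and $\bar V_1$, and none joins $R$ and $\bar V_3$. So each link of $Q_i$ has an end in $V_i\cap U$.

Child 1 has data $f_1,\tau_1,Q_1$ and contracted sets $(L,\bar V_1)$. The links of $Q_0\setminus Q_1$ lie inside $\bar V_1$, so $\mathcal C(L,\bar V_1)/Q_1\subseteq\mathcal G$. This gives (S1), by Lemma 2.7(2).

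Let $u,v\in V_1$, and suppose $S\subseteq Q_1$ covers all $u\bar v$-sets of $\mathcal C(L,\bar V_1)$. By Claim 2.8, applied to $X_3\in\mathcal C(L,R)/S$, it covers those of $\mathcal C(L,R)$ as well. Hence $\pi$ restricted to $V_1$ is Lipschitz for the child. Extend it to $V$ to obtain (S2).

Child 3 has data $f_3,\tau_3,Q_3$ and contracted sets $(\bar V_3,R)$. It is verified in the same way, using $X_{s-1}$. For $i=1,3$, the value of child $i$ is $\pi\cdot\mu_i-\sigma(f_i[U])$.

**Step 4: The middle child.** Apply Lemma 2.3 to $Y_1\subseteq X_2$ and to $\bar X_s\subseteq\bar Y_{s-1}$. We obtain a region $Z'$ with
$$Y_{s-1}\setminus X_2\ \subseteq\ Z'\ \subseteq\ X_s\setminus Y_1\ \subseteq\ U.$$
Child 2 has context $(j-1,q,Z')$, contracted sets $(Y_2,\bar Y_{s-1})$, and data $f_2,\tau_2,Q_2+q$. Conditions (S3) and (S4) hold by construction.

For (S1), consider a jump $(u,v)$ inside $V_2$. Each link of $Q_0\setminus Q_2$ lies inside $V_1$ or inside $V_3$. There are two cases.

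- *The jump leaves no $X_i$.* Suppose $\mathcal C(L,R)/Q_2$ had a $u\bar v$-set. Apply Claim 2.8 with $X_3$, and then with $X_{s-1}$ among the members that do not split $X_3$. This gives a $u\bar v$-set that splits neither $V_1$ nor $V_3$. It belongs to $\mathcal G$, a contradiction.
- *The jump leaves some $X_i$.* Then $u,v\in Y_{s-2}\setminus X_4$. The set $Q_2+q$ covers all $u\bar v$-sets of $\mathcal C(Y_3,\bar Y_{s-2})$, since $Q_0+q$ does and the other links cover no member of this family. By Claim 2.9 with $Y_3\subseteq X_4\subseteq Y_{s-2}$, it covers all $u\bar v$-sets of $\mathcal C$.

In both cases the jump leaves no member of $\mathcal C(Y_2,\bar Y_{s-1})/(Q_2+q)$. This proves (S1).

Let $w'$ and $\Gamma'$ be the tolls and maximum path gains of the new context. We set $\Gamma'(x,x)=0$, and $\Gamma'(x,y)=-\infty$ if there is no path. Define
$$\pi'(x)=\max_y\big(\Gamma'(x,y)+\pi^*(y)\big).$$
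This is a potential for the new context. Since $Z'\subseteq Z$, the auxiliary arcs of the third kind in the old context give
$$0\le\pi'-\pi^*\le\Lambda c(q)+w(A[Z']).\tag{5}$$

Let $u,v\in V_2$ and $S\subseteq Q_2$, and suppose $S+q$ covers all $u\bar v$-sets of $\mathcal C(Y_2,\bar Y_{s-1})$. Claim 2.9 with $Y_2\subseteq X_3\subseteq Y_{s-1}$ gives $\rho_q(u,v)\le c(S)$. Hence $\pi'(v)-\pi'(u)\le\Lambda c(S)$. So $\pi'$ restricted to $V_2$ is Lipschitz for the child. We use $\pi'$ as the child's potential, and a Lipschitz extension of this restriction as its function $\pi$. This gives (S2).

Since $\pi=\pi^*$ at active nodes, we have
$$\begin{aligned}
\pi\cdot\mu_2-\sigma(f_2)&=\pi^*\cdot\tau_2+\sum_{e\in f_2}\big(p_e-w_e-\Lambda c(\bar e)\big),\\
\operatorname{val}(\text{child 2})&=\pi'\cdot\tau_2+\sum_{e\in f_2}\big(p_e-w'_e-\Lambda c(\bar e)\big).
\end{aligned}$$
By (5) and (1), the first quantity exceeds the second by at most
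$$72k\big(\Lambda c(q)+w(A[Z'])\big)+2\lambda c(q).$$
Also $\pi\cdot\mu-\sigma(f[U])\le\sum_i\big(\pi\cdot\mu_i-\sigma(f_i[U])\big)$. Adding the losses from Steps 1 and 2 proves the required inequality.

Finally, a link goes to two children only if it joins $V_2$ to $V_1\cap U$ or to $V_3\cap U$. In the outer child it then has only one end in the set $U$. This proves the last assertions of the lemma. ∎

**Summing the losses.** Starting from the initial state at depth zero, apply Lemma 2.10 to every state with $U\ne\emptyset$, and then Lemma 2.11 to every piece. A state at depth $t$ has $|U|\le n/2^t$ and level at least $h-t$. So the condition $j\ge1$ always holds, and the recursion ends by depth $h$.

Fix a link. At each depth, count its ends in $U$ over all states whose link set contains it. At most one of these states has both ends in $U$. Only that state can increase the count at the next depth, and by at most one. The link therefore has positive weight in at most $t+2$ states at depth $t$. By Lemma 2.10,
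$$\sum_{\text{all pieces }P}\omega(Q_P)=O(h^2)\,\Lambda c(Q^*).\tag{6}$$

It remains to bound the terms $w(A[Z'])$. Consider a middle child with context link $q$, and all pieces that descend from it without passing through another middle child. These pieces share its tolls, and at each depth their sets $U$ are disjoint. By (1), their toll terms sum to at most
$$h\,w(A)\le2h\lambda c(q)\le2\Lambda c(q).$$
This is at most $2\omega(Q_P)$ for the piece $P$ that created the middle child. The pieces in the top context have zero tolls.

By (6), all losses together are $O(kh^2)\Lambda c(Q^*)$. The final states have nonpositive value. Comparing with (4), we get
$$p(f^*)\le\Lambda\sum_{e\in f^*}c(\bar e)+O(kh^2)\,\Lambda c(Q^*).$$
Since $\Lambda=h(h+1)\lambda$, this completes the proof of Theorem 2.2. ∎

## 3. Hardness of Approximation

We now prove Theorem 1.2. A *Label Cover* instance consists of a bipartite graph $J$ without isolated vertices, a label set $\Sigma$, and a relation $R_e\subseteq\Sigma^2$ for each edge $e$. Its value is the largest fraction of edges satisfied by an assignment of one label to each vertex.

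We use the following form of the PCP and parallel repetition theorems [1, 17]; see also [7]. There are constants $C>1$ and $0<\alpha<1$ such that, for every $t$, a 3SAT formula of size $\nu$ can be transformed in time $\nu^{O(t)}$ into an instance whose maximum degree $\Delta$ and label set size are at most $C^t$. The value is 1 if the formula is satisfiable, and at most $\alpha^t$ otherwise.

**The instance.** Put $M=\Delta(|\Sigma|+1)$, and take any $k\ge4M$. The nodes are those of a tree $T$ with root $r$. For each vertex $u$ of $J$, attach a leaf $z_u$ to $r$. For each $u$ and each label $a$, attach a path $P_{u,a}$ to $r$ by its first node. For every edge $e$ at $u$, this path has a node $x_{u,a,e}$ followed immediately by a node $y_{u,a,e}$.

Define a digraph $N$ as follows. For every edge $e=uv$ of $J$, with $u$ on the left, include

- the arcs $(z_u,x_{u,a,e})$ and $(y_{v,a,e},z_v)$ for all $a\in\Sigma$;
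- the *middle arcs* $(y_{u,a,e},x_{v,a',e})$ for all $(a,a')\in R_e$.

Let $E$ be the underlying undirected edges of $N$. For each path $P_{u,a}$, the set $E^*$ contains an edge of cost $\deg_J(u)$ joining its first and last nodes.

Call $W$ *fundamental* if it is the side of an edge of $T$ that does not contain $r$. Put $b(\{z_u\})=\deg_J(u)$ for left vertices, $b(\{z_v\})=-\deg_J(v)$ for right vertices, and $b(W)=0$ for the other fundamental sets. Along the tree edge of $W$, place in $A$
$$k-d_N^{out}(W)+b(W)\ \text{ arcs leaving }W\qquad\text{and}\qquad k-d_N^{in}(W)-b(W)\ \text{ arcs entering }W.$$
Both numbers are at least $k-2M\ge k/2$. Every cut containing two tree edges is thus satisfied by $A$ alone, and only fundamental sets and their complements matter.

An orientation of $E$ is described by the set $N'\subseteq N$ of arcs that it reverses. Put $\beta(W)=d^{out}_{N'}(W)-d^{in}_{N'}(W)$. Before edges of $E^*$ are added, a fundamental set $W$ has
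$$\text{out-degree }\ k+b(W)-\beta(W)\qquad\text{and}\qquad\text{in-degree }\ k-b(W)+\beta(W).\tag{7}$$

**Lemma 3.1.** *If the Label Cover instance has value 1, there is a solution of cost $2|E(J)|$.*

*Proof.* For each vertex, buy the edge of the path of its label, and direct it from the last node to the first. For each edge of $J$, put into $N'$ the three arcs corresponding to the labels of its ends.

Then $\beta(W)=b(W)$ for every fundamental set, except that some proper suffixes of chosen paths have $\beta(W)=1$. By (7), each of these lacks one leaving arc, which the bought edge supplies. ∎

**Lemma 3.2.** *If $F$ is feasible, the Label Cover instance has value at least $(2|E(J)|/c(F))^2$.*

*Proof.* Fix a feasible orientation. By (7), $\beta(W)=b(W)$ for every fundamental set crossed by no edge of $F$. Hence exactly $\deg_J(u)$ arcs of $N'$ meet $z_u$, and equally many arcs of $N'$ enter and leave each entire path.

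If the edge of a path is not bought, then $\beta$ vanishes on all its suffixes, and hence on each of its nodes. Each such node has only entering or only leaving arcs in $N$. So $N'$ avoids that path.

Let $t_e$ be the number of middle arcs of $N'$ belonging to $e$, and let $\ell_u$ be the number of labels bought at $u$. We have shown that $\sum_{e\ni u}t_e=\deg_J(u)$ and $\ell_u\ge1$ for every $u$. Therefore
$$\sum_et_e=|E(J)|,\qquad\sum_{e=uv}t_e(\ell_u+\ell_v)=c(F).$$
Give each vertex an independent, uniformly random bought label. The expected number of satisfied edges is at least
$$\sum_{e=uv}\frac{t_e}{\ell_u\ell_v}\ \ge\ \sum_{e=uv}\frac{4t_e}{(\ell_u+\ell_v)^2}\ \ge\ \frac{4|E(J)|^3}{c(F)^2},$$
where the last step is Jensen's inequality. ∎

*Proof of Theorem 1.2.* The two lemmas give a gap of $\alpha^{-t/2}$ for every $k\ge8C^{2t}$. For fixed $k$, take the largest $t$ satisfying this inequality. The reduction is then polynomial, and the gap is $k^{\Omega(1)}$ for sufficiently large $k$.

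For the second part, take $t=\lceil(\log\nu)^{2/\varepsilon}\rceil$ and $k=\lceil8C^{2t}\rceil$. The instance has size $\nu^{O(t)}$, which is quasi-polynomial. The gap $2^{\Omega(t)}$ exceeds $2^{\log^{1-\varepsilon}n}$ for large $\nu$. ∎

## 4. Discussion

The integrality gap of Singh and Végh arises because one edge can contribute to many cuts at once. Our two theorems show when this makes approximation hard. If $k$ is large, many independent flows can reach different cuts covered by the same edge, and this is enough to encode Label Cover. If $k$ is small, only $O(k)$ reversed arcs and jumps cross the cuts at which a single edge is needed. The sharing is then confined to nested regions, where dynamic programming can account for it.

Two questions remain. First, we do not know whether there is a constant-factor approximation for each fixed $k\ge2$. We have not optimized the exponent of the logarithm, but the greedy loop already contributes one logarithmic factor, so a constant seems to need a further idea. Second, the correct exponent of $k$ lies between the $\delta$ of Theorem 1.2 and 2, up to polylogarithmic factors, and remains to be determined.
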